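# APPROXIMATING WEIGHTED TREE AUGMENTATION WITH ARBITRARY DEMANDS VIA A LIFTED RELAXATION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study weighted tree augmentation when every tree-edge has a demand and must be covered by that many distinct links. Equivalently, the task is to cover a laminar family of cuts with arbitrary requirements at minimum cost. The best published approximation guarantee that we know is 2. For every fixed $\epsilon>0$, we give a randomized polynomial-time $(\frac32+\epsilon)$-approximation algorithm, with no restriction on costs or demands. The algorithm builds a lifted relaxation around a given fractional solution. It then either separates that solution from the integral solutions or rounds it.

## 1. INTRODUCTION

An instance of *weighted tree augmentation with demands* consists of a tree $T$, a set $L$ of *links* with nonnegative costs $c$, and a nonnegative integer demand $d_e$ for each edge $e$ of $T$. A link joins two nodes and *covers* the edges of the tree path between them. Parallel links are allowed, but each link can be bought only once. A set $F\subseteq L$ is *feasible* if every edge $e$ is covered by at least $d_e$ links of $F$. We seek a feasible set of minimum cost $\mathrm{opt}$.

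Unit demands have received the most attention, starting with the 2-approximation of Frederickson and JáJá [12]. For unit costs, Cheriyan and Gao [6] obtained $\frac32+\epsilon$ relative to a Lasserre relaxation, and Cecchetto, Traub and Zenklusen [4] later obtained 1.393. For bounded costs, Adjiashvili [1] broke the factor 2, and Fiorini, Groß, Könemann and Sanità [11] reached $\frac32+\epsilon$. Traub and Zenklusen [16] achieved $\frac32+\epsilon$ for arbitrary costs, and Cohen-Addad, Drygala, Klein and Svensson [9] improved this to 1.49. The integrality ratio of the covering LP lies between $\frac32$ [8] and 1.86 [2].

Multiple coverings of laminar families were studied by Cheriyan, Jordán and Ravi [7]. For general demands, total unimodularity gives a 2-approximation, matching Jain's guarantee for survivable network design [14]. We know of no published improvement for arbitrary costs, even with demands at most two.

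**Theorem 1.1.** *For every fixed $\epsilon>0$, there is a randomized polynomial-time algorithm for weighted tree augmentation with arbitrary demands that returns a feasible set of expected cost at most $(\frac32+\epsilon)\,\mathrm{opt}$.*

Since a laminar family has a tree representation, the theorem applies to covering any explicitly given laminar family with arbitrary requirements. In particular, it applies to augmenting a graph to any edge-connectivity $k$ when its cuts of size less than $k$ are pairwise non-crossing.

The theorem does not improve the ratio 1.49 for unit demands, and it does not determine the integrality ratio of the covering LP. The exponent of the running time grows very quickly with $1/\epsilon$.

We follow a known plan. The tree is divided into parts that can be handled by dynamic programming. One rounding pays once for links inside a part and twice for links between parts. A second rounding, based on matching, does the reverse. Averaging the two is due to [1, 11], and the division of the tree at weakly coupled edges is in the spirit of [9]. The ellipsoid method is used as in [4].

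With unit demands, edges of large fractional load can be covered at negligible cost and contracted. Here such edges may have large demands, so both roundings must nearly preserve their loads. Concentration handles edges whose load far exceeds the contribution of a single part. It fails for edges just above the threshold that defines the parts, wherever that threshold is placed. Our main device for these edges is a system of *quotas*, combined with matroid exchange (Lemma 4.3).

A second difficulty is that an optimal solution may use many links on an edge of small fractional load. Lemma 5.2 shows that what the first rounding loses for this reason is saved by the second. We also use ideas from swap rounding for matchings [5] and from quasi-uniform sampling [17].

Section 2 collects notation and standard results. Section 3 introduces the initial LP and a completion lemma. Section 4 decomposes the tree, and Section 5 constructs the lifted relaxation. Sections 6 and 7 give the two roundings, and Section 8 combines them.

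## 2. PRELIMINARIES AND NOTATION

We assume that $L$ is feasible and that $1/\epsilon\ge100$ is an integer. It suffices to prove a guarantee of $\frac32+O(\epsilon)$, where $O(\cdot)$ hides absolute constants.

**Links and arms.** Root the tree. The *apex* of a link is the highest node of its path. The apex divides the path into at most two nonempty downward paths, called *arms*. Let $\delta(e)$ be the set of links that cover $e$.

**Vectors.** For $x\in\mathbb R^L$ and $J\subseteq L$, the *mass* of $J$ is $x(J)=\sum_{\ell\in J}x_\ell$. We write $c(x;J)=\sum_{\ell\in J}c_\ell x_\ell$ and $c(x)=c(x;L)$.

**Downward paths.** The incidence matrix of edges and downward paths is a network matrix, hence totally unimodular [15]. This gives part (a) below. Part (b) follows by applying (a) to the arms, because the two arms of a link are edge-disjoint.

**Lemma 2.1.** *(a) Suppose that values in $[0,1]$ on a family of downward paths sum to at least an integer $b_e$ on each edge $e$. Then these values form a convex combination of subfamilies having at least $b_e$ paths through each $e$.*

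*(b) Given $w\in[0,1]^L$, one can find in polynomial time a subset $H$ of its support with $c(H)\le2c(w)$ and $|H\cap\delta(e)|\ge\lfloor w(\delta(e))\rfloor$ for all $e$.*

**Parity inequalities.** Let the rows of a 0/1 matrix $A$ be the edges of disjoint rooted trees. Suppose that each column $j$ is the incidence vector of a set $P_j$ of one of two kinds: a downward path, or a union of at most two paths starting at the roots of distinct trees.

Let $R$ be a set of edges. Let $W$ be a set of columns with $|P_j\cap R|$ odd, such that $d(R)-|W|$ is odd. The corresponding *parity inequality* is
$$\sum_{j\notin W}\Big\lceil\frac{|P_j\cap R|}2\Big\rceil z_j+\sum_{j\in W}\Big\lfloor\frac{|P_j\cap R|}2\Big\rfloor z_j\ \ge\ \frac{d(R)-|W|+1}2 .\tag{1}$$
It is obtained by summing the rows of $Az\ge d$ in $R$, adding one bound $z_j\ge0$ or $-z_j\ge-1$ for each odd column, halving, and rounding up.

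**Theorem 2.2** (Edmonds and Johnson [10]; see [15, Chapter 36]). *One can optimize in polynomial time over the integer solutions of $Az\ge d$ with integer bounds. The convex hull of the 0/1 solutions is described by $Az\ge d$, $0\le z\le1$, and the parity inequalities.*

To obtain this form of their theorem, add slack variables and subtract from each row the rows of its child edges. The transformation is unimodular, and it leaves every column with absolute sum at most two. This application to tree augmentation is due to [11].

## 3. INITIAL LP RELAXATION

The initial relaxation is
$$(LP_0)\qquad\min\{c(x):\ x(\delta(e))\ge d_e\ \ \forall e,\quad 0\le x\le1\}.$$
We derive Theorem 1.1 from the following result.

**Theorem 3.1.** *Given a rational feasible solution $x$ of $(LP_0)$, a polynomial-time algorithm does one of the following, and decides deterministically which:*

1. *It returns an inequality violated by $x$ and satisfied by the incidence vector $\chi^F$ of every feasible set $F$. Its encoding length is polynomial in the size of the instance, independently of $x$.*
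2. *It returns a random feasible set of expected cost at most $(\frac32+O(\epsilon))c(x)$.*

Fix $x$. Buy every link with $x_\ell\ge\frac23$, at cost at most $\frac32c_\ell x_\ell$. Delete these links and reduce the demands accordingly. The restrictions of $x$ and of every feasible set remain feasible. Thus we may make the following assumption.

**Assumption:** $x_\ell<\frac23$ for every link $\ell$.

Put $\mathrm{load}(e)=x(\delta(e))$. For $\nu\ge1$, call a random set $Y\subseteq L^*\subseteq L$ *$\nu$-concentrated on $L^*$* if, for every $J\subseteq L^*$,
$$\mathbf E|Y\cap J|\ge x(J)\qquad\text{and}\qquad\mathrm{Var}|Y\cap J|\le\nu\,\mathbf E|Y\cap J|.$$

**Lemma 3.2** (Completion). *Let $Y$ be $\nu$-concentrated on $L^*$, and let $G\supseteq Y$ be a random set of links. Suppose that every edge $e$ satisfies one of the following:*

*(a) $|G\cap\delta(e)|\ge d_e-4\epsilon\,\mathrm{load}(e)$ in every outcome;*

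*(b) $x(\delta(e)\setminus L^*)\le\epsilon\,\mathrm{load}(e)$ and $\mathrm{load}(e)\ge3\nu/\epsilon^5$.*

*Then $G$ can be extended in polynomial time to a feasible set, at expected additional cost $O(\epsilon)c(x)$.*

*Proof.* Put $M=2\nu/\epsilon^4$. Order the links by nondecreasing depth of their apexes. Consider an arm of a link $\ell\in L^*$. For each edge $e$ of the arm, let $J_e$ consist of the links of $L^*\cap\delta(e)$ preceding $\ell$. These sets form a chain, since a preceding link that covers an edge of the arm also covers all its higher edges. Call the arm *bad* if, for some $e$,
$$|Y\cap J_e|<(1-2\epsilon)x(J_e)-M.$$

For each $i\ge0$, take the smallest set $J$ in the chain with mass at least $M(1+\epsilon)^i$, if there is one. If all these sets satisfy $|Y\cap J|\ge(1-\epsilon)x(J)$, the arm is not bad. By Chebyshev's inequality, the arm is therefore bad with probability at most
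$$\sum_{i\ge0}\frac{\nu}{\epsilon^2M(1+\epsilon)^i}\le\epsilon .$$

For $\ell\notin G$, put $w_\ell=x_\ell$ if $\ell$ has a bad arm. Put $w_\ell=0$ for all other links. We claim that every edge satisfies
$$|G\cap\delta(e)|+w(\delta(e))\ge d_e-4\epsilon\,\mathrm{load}(e).\tag{2}$$
Only case (b) needs proof. Take the last link of $L^*\cap\delta(e)$ whose arm through $e$ is not bad. Its predecessors $J_e$ contribute at least $(1-2\epsilon)x(J_e)-M$ to the left side. Each later link of $L^*\cap\delta(e)$ contributes at least its $x$-value; if there is no such last link, this holds for all of them. Hence the left side is at least $(1-3\epsilon)\mathrm{load}(e)-M-1$, which proves (2).

Now add $12\epsilon x_\ell$ to $w_\ell$ for every $\ell\notin G$. We still have $w\le1$. If $|G\cap\delta(e)|<d_e$, our assumption gives $x(\delta(e)\setminus G)\ge\frac13\mathrm{load}(e)$. Thus $w$ meets the residual demands. Since $\mathbf E\,c(w)\le14\epsilon c(x)$, Lemma 2.1(b) finishes the proof. □

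## 4. DECOMPOSITION OF THE TREE

This section divides the tree into *cells*, in three steps. We use the constants
$$\rho=\frac{30}{\epsilon^6},\qquad\sigma=\frac{\epsilon^3}{4\rho^{2/\epsilon}},\qquad\Delta(k)=(1+k/\epsilon)^{1/\sigma^2}.$$

**4.1. Branches.** For a threshold $k$, obtain $T_k$ by contracting every edge with load greater than $k$ or with demand zero. From now on, arms and apexes refer to the contracted tree.

For a non-root node $v$, let $S_0(v)$ consist of its parent edge. Obtain $S_{i+1}(v)$ from $S_i(v)$ by adding each child edge $e$ such that the links covering both $e$ and an edge of $S_i(v)$ have mass at least $\epsilon$. At the root, all these sets are empty. A link covers at most two edges at $v$, so $|S_i(v)|\le(1+k/\epsilon)^i$.

Call a link *$i$-split* if, at its apex $v$, one arm starts with an edge of $S_i(v)$ and the other with an edge of $S_{i+1}(v)\setminus S_i(v)$. A link is $i$-split for at most one $i$. Fix $i\in\{1,\dots,1/\sigma^2\}$ such that the set $L^{\rm split}$ of these links satisfies
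$$c(x;L^{\rm split})\le\sigma^2c(x).$$

A child edge of $v$ is *strong* if it belongs to $S_i(v)$, and *weak* otherwise. A *branch* consists of a weak edge, called its *top edge*, and all edges reached from it by descending along strong edges. A link is *anchored* if one of its arms starts with a strong edge, and *free* otherwise.

For each anchored link that is not split, discard any arm starting with a weak edge. Intersect every remaining arm with the branch containing its first edge. We call the resulting paths *pieces*. A piece inherits the cost and the $x$-value of its link. A link is a *stray* of a branch if it covers an edge of the branch but has no piece in it.

**Lemma 4.1.** *(a) The strays of a branch cover its top edge and have mass less than $\epsilon$.*

*(b) On every contracted edge, the anchored links have mass at most $k\Delta(k)$.*

*Proof.* Let the top edge $e$ be a child edge of $v$. A stray either covers $e$ and the parent edge of $v$, or covers $e$ and a strong child edge of $v$ without being split. If $e\notin S_{i+1}(v)$, these links have total mass less than $\epsilon$. Otherwise the second kind does not occur, and the bound follows from $e\notin S_1(v)$.

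For (b), an anchored link covering an edge contracted into $v$ covers an edge of $S_i(v)$. □

Define
$$k_1=\rho^{1+1/(\epsilon\sigma^2)},\qquad k_j=\frac1\epsilon\sum_{j'<j}k_{j'}\Delta(k_{j'})\quad(j\ge2).$$
Perform the construction for each $k_j$ with $j\le1/\epsilon$. Call a link *new* at $j$ if $j$ is the first index at which it is anchored. For some $j$, the set $L^{\rm new}$ of these links has $c(x;L^{\rm new})\le\epsilon c(x)$. We fix $k=k_j$ and its decomposition. Lemma 4.1(b), applied to the earlier thresholds, gives
$$x\big(\{\ell\in\delta(e)\setminus L^{\rm new}:\ \ell\text{ anchored}\}\big)\le\epsilon k\qquad\text{whenever }\mathrm{load}(e)>k.\tag{3}$$

**4.2. The window and its quotas.** For an edge $e$ of $T_k$, let $h(e)$ be the minimum load on the path from $e$ to the top edge of its branch, inclusive. Thus $h$ does not increase down a branch.

Put $h(\ell)=\infty$ for a free link. For an anchored link that is not split, let $h(\ell)$ be the $h$-value of the parent edge of its apex. In both cases, $h(e)\le h(\ell)$ for every edge $e$ in a piece of $\ell$.

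Consider the disjoint intervals $(\rho^{1+j/\epsilon},\rho^{1+(j+1)/\epsilon}]$, for $0\le j<1/\sigma^2$. Choose one, denoted $(a,b]$, such that the links with $h(\ell)\in(a,b]$ contribute at most $\sigma^2c(x)$ to the fractional cost. Note that $\rho\le a<b\le k$. We use the following terms.

- A *window edge* has $h(e)\in(a,b]$.
- A *middle link* is split or has $h(\ell)\in(a,b]$. It is *small* if $x_\ell<\sigma$.
- A *far link* is not split and has $h(\ell)>b$.

Every link covering a window edge is a middle link, a far link, or a stray of its branch.

Let $\Phi(e)$ be the set of pieces of far links that contain $e$. If $h(e)\le b$ and $e'$ lies below $e$ in the same branch, then
$$\Phi(e')\subseteq\Phi(e).\tag{4}$$
Indeed, a far piece starts with the top edge of its branch, or immediately below an edge with $h$-value greater than $b$. Hence the sets $\Phi(e)$ with $h(e)\le b$ form a laminar family.

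Put $\mu_\ell=\min\{1,x_\ell/\sigma\}$ on middle links, and $\mu_\ell=0$ elsewhere. Apply Lemma 2.1(b) to $\mu$ to obtain a set $H$ of middle links with $c(H)\le4\sigma c(x)$. With $u=\epsilon a$, define the *quota* of a window edge by
$$r_e=\max\Big\{0,\ u\Big\lfloor\frac{d_e-\mu(\delta(e))}u\Big\rfloor-u\Big\}.$$
A set of links or pieces *meets* this quota if it supplies at least $r_e$ members of $\Phi(e)$.

**Lemma 4.2.** *Every window edge $e$ has the following properties.*

*(a) $r_e\le x(\Phi(e))\le b$.*

*(b) $|H\cap\delta(e)|+r_e\ge d_e-3\epsilon\,\mathrm{load}(e)$.*

*(c) If $r_e>0$, the small links in $\delta(e)$ have mass at most $4\sigma b$.*

*(d) A feasible set meets the quota of $e$ if, within $\delta(e)$, it has no stray of the branch and at most $u$ small links.*

*Proof.* Let $m$ be the mass of middle links in $\delta(e)$. Then
$$d_e\le x(\Phi(e))+m+\epsilon\qquad\text{and}\qquad m\le\mu(\delta(e)).$$
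This gives the first inequality in (a). The second follows by applying (4) to the edge attaining $h(e)$.

The left side of (b) is at least $d_e-2u-1$, and $u=\epsilon a\le\epsilon\,\mathrm{load}(e)$.

If $r_e>0$, then $\mu(\delta(e))<d_e$, so $\mu(\delta(e))-m\le b+\epsilon$. Each small link contributes $(1/\sigma-1)x_\ell$ to this difference, and no link contributes negatively. This proves (c).

Finally, $\delta(e)$ contains at most $\mu(\delta(e))$ middle links that are not small. The set in (d) therefore supplies at least $d_e-\mu(\delta(e))-u$ members of $\Phi(e)$. □

**4.3. Cells.** Let $\gamma(s)$ be the minimum cost of a set of far pieces meeting the quotas of all window edges with $h(e)\le s$. Lemmas 2.1(a) and 4.2(a) give $\gamma(b)\le2c(x)$. We can therefore fix $t\in\{a,a\rho,\dots,b/\rho\}$ with
$$\gamma(\rho t)-\gamma(t)\le2\epsilon c(x).$$
A *cell* $Z$ consists of a highest edge $f_Z$ of a branch with $h(f_Z)\le t$, together with all edges below it in that branch. Observe that $\mathrm{load}(f_Z)\le t$.

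The next lemma says that the quotas just above the cells are cheap to meet, however the quotas inside the cells have been met.

**Lemma 4.3** (Extension). *For each cell $Z$, let $X_Z\subseteq\Phi(f_Z)$ meet the quotas in $Z$. By adding far pieces of total cost at most $2\epsilon c(x)$, we can meet the quotas of all window edges with $h(e)\le\rho t$.*

*Proof.* The subsets of $\Phi(f_Z)$ meeting the quotas in $Z$ are the spanning sets of a matroid, because their complements are the independent sets of a laminar matroid. We may assume that $X_Z$ is a base.

Let $\Gamma$ attain $\gamma(\rho t)$. For each cell, let $B$ be a cheapest base contained in $\Gamma\cap\Phi(f_Z)$, and let $D$ be the rest of $\Gamma\cap\Phi(f_Z)$. By Brualdi's exchange theorem [3], there is a bijection $\phi:X_Z\setminus B\to B\setminus X_Z$ such that $B-\phi(p)+p$ is a base for every $p$. For $p\in D\cap X_Z$, this base lies in $\Gamma$, so $c(\phi(p))\le c(p)$. Consequently,
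$$(D\setminus X_Z)\ \cup\ \phi(D\cap X_Z)$$
is disjoint from $X_Z$, has $|D|$ elements, and costs at most $c(D)$.

Add this set for every cell, and add the pieces of $\Gamma$ that reach no cell. We now have as many pieces as $\Gamma$ in each $\Phi(f_Z)$. By (4), all quotas with $t<h(e)\le\rho t$ are met. The bases $B$ together cost at least $\gamma(t)$, so the added cost is at most $\gamma(\rho t)-\gamma(t)$. A cheapest extension can be found by linear programming. □

From now on, we restrict the pieces to the cells and discard those that become empty. A link that is not split is a *cross link* if $h(\ell)>t$, and an *inner link* otherwise. The pieces of an inner link lie in one cell. A cross link has at most two pieces, and they start with the top edges of distinct cells.

Let $L^*$ consist of the cross links, $L^{\rm split}$ and $L^{\rm new}$. Call the members of $L^*$ that are not cross links *extra*. Their fractional cost is at most $2\epsilon c(x)$.

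**Lemma 4.4.** *Let $e$ be an edge of $T$ with positive demand that lies in no cell. Then $x(\delta(e)\setminus L^*)\le\epsilon\,\mathrm{load}(e)$ and $\mathrm{load}(e)>t$. Moreover, $\mathrm{load}(e)>\rho t$ unless $e$ is a window edge with $h(e)\le\rho t$.*

*Proof.* If $\mathrm{load}(e)>k$, use (3) and $k\ge\rho t$. Otherwise $\mathrm{load}(e)\ge h(e)>t$. Every inner link covering $e$ is then a stray of its branch, and Lemma 4.1(a) applies. □

## 5. LIFTED RELAXATION AND ITS PROPERTIES

The lifted relaxation has one group of variables for each rounding, and one constraint bounding the sum of their costs. Put $K=k^2/\epsilon+k$.

**5.1. Configurations.** A *configuration* of a cell $Z$ is a set $X$ of at most $t/\epsilon$ cross links with pieces in $Z$ that meets the quotas in $Z$.

A *plan* for $(Z,X)$ assigns a set $P_e\subseteq\delta(e)$ to every edge of $Z$, with $X\subseteq P_{f_Z}$ and $d_e\le|P_e|\le K+k+t/\epsilon$. Its *price* is
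$$c(P_{f_Z})+\sum_{e\in Z}c\Big(\bigcup_{e'\text{ child of }e\text{ in }Z}P_{e'}\setminus P_e\Big).$$
The union of the sets $P_e$ satisfies the demands of $Z$ and costs at most this price. Let $\kappa(Z,X)$ be the minimum price. Each edge has at most $\Delta(k)$ children in its cell, so dynamic programming finds an optimal plan in polynomial time.

**Lemma 5.1.** *Let $X$ be a configuration of $Z$. Let $S$ be a set of inner links of $Z$ with at most $K$ on any edge of $Z$, and let $\Pi$ be a set of pieces in $Z$. If $X$, $S$ and $\Pi$ together supply $d_e$ distinct pieces through every $e\in Z$, then $\kappa(Z,X)\le c(X)+c(S)+c(\Pi)$.*

*Proof.* Work downward. Start $P_{f_Z}$ with $X$, and start the set of a child $e'$ of $e$ with $(P_e\cup S)\cap\delta(e')$. Whenever a set is too small, add links whose pieces in $\Pi$ contain the edge, until its demand is met exactly.

Demands in $Z$ are at most $k$, so each set has at most $k$ links outside $X\cup S$. A link of $S$ is charged once, at its apex. A link added for a piece is inherited along the rest of that piece, so it is charged at most once for that piece. □

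Put $\omega_Z=\min_X\kappa(Z,X)$. By Lemma 2.1(a), a cheapest base of the quota matroid of $Z$ has size at most $x(\Phi(f_Z))\le t$ and cost at most the fractional cost of $\Phi(f_Z)$. It therefore gives a configuration. Also, the values $x/(1-\epsilon)$ on the pieces satisfy the demands of all cells, by Lemma 4.1(a). Hence Lemmas 2.1(a) and 5.1 give
$$\sum_Z\omega_Z\le5c(x).\tag{5}$$

Working upward in a cell, call a window edge *essential* if its quota exceeds the sum of the quotas of the highest essential edges below it. Meeting the essential quotas suffices to meet all quotas. Each essential edge raises this sum by at least $u$, so a cell has at most $t/u$ essential edges.

For $y\in\mathbb R^L$, define the linear function
$$\pi_Z(y)=y(\text{strays of the branch of }Z)+\frac\epsilon t\,y(\delta(f_Z))+\frac1u\sum_{e\in Z\text{ essential}}y(\text{small links in }\delta(e)).$$
Lemmas 4.1(a) and 4.2(c) yield
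$$\pi_Z(x)\le2\epsilon+4\sigma(b/u)^2=3\epsilon.\tag{6}$$

**5.2. Thinning.** A piece through $e$ is *typical at $e$* if the pieces through $e$ that start at least as high have mass at least $\epsilon$. For an edge $e$ of a cell, let $U(e)$ be the set of links in $\delta(e)$ that have no piece typical at $e$. The atypical pieces and the strays each have mass less than $\epsilon$. Thus
$$x(U(e))\le2\epsilon.\tag{7}$$

**Lemma 5.2** (Thinning). *For every feasible set $F$, we can keep a subset of its pieces so that each edge $e$ of each cell lies in at least $d_e-|F\cap U(e)|$ and at most $K$ kept pieces.*

*Proof.* Put $m_e=\max\{0,d_e-|F\cap U(e)|\}\le k$. At least $m_e$ pieces of $F$ are typical at $e$. Process the edges from the leaves upward. While fewer than $m_e$ selected pieces contain $e$, select another piece of $F$ typical at $e$, and call $e$ its *witness*. Then examine the selected pieces in reverse order, deleting each one whose removal preserves all the bounds $m_e$. Fix an edge $f$; we count the kept pieces through it.

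First consider those with a witness strictly above $f$. The edges below the witness of a piece were satisfied by pieces selected earlier. Thus, if the piece is kept, some edge $e$ on it, at or above its witness, lies in exactly $m_e$ kept pieces. Take the lowest such edge over all the pieces under consideration. They all contain it, so there are at most $k$ of them.

Next consider those with a witness $e$ at or below $f$. By typicality, the pieces containing both $e$ and $f$ have mass at least $\epsilon$. Since $\mathrm{load}(f)\le k$, all these witnesses lie on at most $k/\epsilon$ downward paths from $f$. Fix one path, and take the last selected piece through $f$ with a witness $e$ on this path. The earlier such pieces also contain $e$, so there are at most $m_e\le k$ in all.

The total is at most $k+k^2/\epsilon=K$. □

**5.3. The relaxation.** Regard the cells as disjoint rooted trees. Let $A$ have a row for each of their edges. It has one column for each cross link, representing the union of its pieces, and one column for each piece of every other link. A column has the cost of its link. Theorem 2.2 applies to $A$, and distinct columns through an edge belong to distinct links.

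Let $Q$ be the convex hull of the integer vectors $(z,s)$ satisfying
$$Az+s\ge d,\qquad0\le z\le1,\qquad0\le s\le d.$$
For each cross link with a piece, designate a cell containing one of its pieces as its *home*. Given variables $\lambda_{Z,X}$ for the configurations, let $p_\ell$ be the sum of $\lambda_{Z,X}$ over the configurations of the home of $\ell$ that contain $\ell$. Put $p_\ell=0$ if $\ell$ has no home.

The system $(LP_x)$, in the variables $(y,\lambda,w,z,s)$, is
$$\begin{aligned}
&\lambda\ge0,\quad\textstyle\sum_X\lambda_{Z,X}=1&&\text{for each cell }Z,\\
&w_\ell\ge0,\quad p_\ell+w_\ell\ge y_\ell,\quad z_\ell\ge y_\ell&&\text{for each cross link }\ell,\\
&(z,s)\in Q,\quad s_e\le y(U(e))&&\text{for each edge }e\text{ of a cell},\\
&C_{\rm I}+C_{\rm II}\le3c(y)+c(y;L^{\rm split})+\textstyle\sum_Z\omega_Z\pi_Z(y),
\end{aligned}$$
where
$$C_{\rm I}=\sum_{Z,X}\lambda_{Z,X}\,\kappa(Z,X)+c(w),\qquad C_{\rm II}=c(z).$$

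**Lemma 5.3.** *For every feasible set $F$, the system $(LP_x)$ has a solution with $y=\chi^F$.*

*Proof.* Apply Lemma 5.2. Let $z$ select the cross links of $F$ and the kept pieces of its other links. Put $s_e=\min\{d_e,|F\cap U(e)|\}$.

Call a cell *exceptional* if $\pi_Z(\chi^F)\ge1$. In such a cell, put all the weight of $\lambda$ on a configuration attaining $\omega_Z$. The term $\omega_Z\pi_Z(\chi^F)$ pays for it.

In any other cell, $F$ has no stray, fewer than $t/\epsilon$ links on $f_Z$, and fewer than $u$ small links on each essential edge. By Lemma 4.2(d), the cross links of $F$ with pieces in $Z$ form a configuration $X$. Choose it. Apply Lemma 5.1, taking $S$ to be the inner links of $F$ with two kept pieces in $Z$, and $\Pi$ to be the remaining pieces of $F$ in $Z$.

Finally, put $w_\ell=1$ for the cross links of $F$ whose home is missing or exceptional, and $w_\ell=0$ otherwise. Each link of $F$ is now charged at most the following multiples of its cost.

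| Link | In $C_{\rm I}$ | In $C_{\rm II}$ |
|---|---|---|
| cross | 2 | 1 |
| inner, two kept pieces | 1 | 2 |
| inner, at most one kept piece | 2 | 1 |
| split | 2 | 2 |

This proves the cost constraint. The other constraints hold by construction. □

## 6. ALGORITHM I: ROUNDING BY LOCAL SAMPLING

In this section and the next, fix a solution of $(LP_x)$ with $y=x$.

**Lemma 6.1.** *One can sample in polynomial time a feasible set of expected cost at most $C_{\rm I}+O(\epsilon)c(x)$.*

*Proof.* Independently for each cell, sample a configuration from $\lambda$ and buy the links of an optimal plan for it.

Form a set $Y$ as follows. Include each cross link that occurs in the configuration of its home. If a cross link $\ell$ is not included, add it independently with probability
$$q_\ell=\frac{x_\ell-p_\ell}{1-p_\ell}\ \text{ if }p_\ell<x_\ell,\qquad q_\ell=0\ \text{ otherwise}.$$
Add each extra link independently with probability $x_\ell$. Buy $Y$, the set $H$, and the extension from Lemma 4.3. Let $G$ be the set of all links bought. Its expected cost is at most $C_{\rm I}+O(\epsilon)c(x)$.

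Fix $J\subseteq L^*$ and put $N=|Y\cap J|$. We have $\mathbf EN\ge x(J)$. Given the configurations, $N$ is a sum of independent indicators, so its expected conditional variance is at most $\mathbf EN$. Its conditional mean is a constant plus a sum of independent terms, one for each cell. The term of a cell is the sum of $1-q_\ell$ over the links of $J$ that have this home and occur in its configuration. Each term lies in $[0,t/\epsilon]$, and their expectations sum to at most $\mathbf EN$. Therefore
$$\mathrm{Var}\,N\le(1+t/\epsilon)\mathbf EN,$$
and $Y$ is $\nu$-concentrated on $L^*$ with $\nu=2t/\epsilon$.

It remains to check the hypotheses of Lemma 3.2. The demands inside the cells are met. A window edge with $t<h(e)\le\rho t$ satisfies condition (a), by Lemmas 4.2(b) and 4.3 and because $H$ contains no far link. Every other edge with positive demand satisfies condition (b), by Lemma 4.4 and $\rho t\ge3\nu/\epsilon^5$. □

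## 7. ALGORITHM II: ROUNDING BY MATCHING

Let $Q_0$ be the convex hull of the 0/1 solutions of $Az\ge d$. We first remove the deficits $s$, and then sample from $Q_0$ with small variance.

**Lemma 7.1.** *One can find $\tilde z\in Q_0$ with $c(\tilde z)\le C_{\rm II}+O(\epsilon)c(x)$ and $\tilde z_\ell\ge x_\ell$ for every cross link.*

*Proof.* Put $\hat x=x/(1-\epsilon)\le0.7$. For $\theta\in\{1,\frac43\}$, use Lemma 2.1(a) independently in each cell to sample pieces with marginals $\theta\hat x$ that satisfy its demands. Select a cross link if either of its pieces is sampled. If it has no piece, select it with probability $\theta\hat x_\ell$.

The mean is a point $z(\theta)\in Q_0$, each of whose coordinates equals $\theta\hat x_\ell$ or $1-(1-\theta\hat x_\ell)^2$. Write $z^\circ=z(\frac43)$. Direct calculation gives
$$z^\circ\ge\tfrac{13}{12}z(1),\qquad Az^\circ\ge\tfrac43d,\qquad c(z^\circ)\le3c(x).$$

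Write a parity inequality (1) as $\alpha^\top z\ge\beta$. Since $\alpha\ge0$, we need only consider $\beta\ge1$. The first bound above shows that its slack at $z^\circ$ is at least $\frac1{12}$. The second bound and the derivation of (1) show that this slack is at least $\frac12(|R|/3-1)$, since every edge of a cell has positive demand. Together,
$$\alpha^\top z^\circ\ge\beta+|R|/48.$$

Applying the derivation of (1) to $Az+s\ge d$ shows that $\alpha^\top z+s(R)\ge\beta$ on $Q$. Hence (7) gives
$$\alpha^\top z\ge\beta-2\epsilon|R|.$$
It follows that $\tilde z=(1-96\epsilon)z+96\epsilon z^\circ$ satisfies all parity inequalities. Likewise, $A\tilde z\ge d$, so $\tilde z\in Q_0$ by Theorem 2.2. Both $z$ and $z^\circ$ dominate $x$ on the cross links, and $c(\tilde z)\le C_{\rm II}+288\epsilon c(x)$. □

**Lemma 7.2.** *One can sample in polynomial time a feasible set of expected cost at most $C_{\rm II}+O(\epsilon)(C_{\rm II}+c(x))$.*

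*Proof.* Decompose $\tilde z$ into a distribution $\mathcal D$ over 0/1 solutions [13]. View each solution as a set of pieces. A cross link with no piece is given a dummy home piece that covers nothing. We run a Markov chain on sets of pieces satisfying the demands of all cells. In its states, the two pieces of a cross link may disagree. The initial state is drawn from $\mathcal D$.

**One step.** Let $\xi$ be the current state, and draw $\xi'$ independently from $\mathcal D$. In each cell, direct the pieces downward and the tree-edges upward. A set of pieces then defines a circulation, in which the flow on an edge is the number of pieces through it.

Decompose the difference of the two circulations into simple unit cycles that agree with it in sign. Applying any subfamily of these cycles to $\xi$ leaves each coordinate between its old and new values, so it preserves the demands. Each cycle visits the root of its cell at most once, and hence contains at most two pieces of cross links. A dummy piece on which $\xi$ and $\xi'$ differ forms a cycle by itself.

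Whenever two cycles contain the two pieces of a cross link, connect them by a *joint*. The resulting multigraph has maximum degree two. Delete each joint independently with probability $\epsilon$, and call the remaining components *segments*. The segment containing a given cycle has at most $4/\epsilon$ pieces of cross links in expectation.

Apply each segment independently with probability $\eta=1/|L|$. Run $\lceil|L|\ln|L|\rceil$ steps, and buy every link with a piece in the final state.

**Cost.** In each step, every piece takes its value from $\xi'$ with probability $\eta$. Its marginal therefore remains the corresponding coordinate of $\tilde z$.

Let $g$ be the probability that the two pieces of a cross link $\ell$ disagree. An existing disagreement disappears with probability $\eta$. To create one, both pieces must differ from $\xi'$, their joint must be deleted, and exactly one of their segments must be applied. Thus one step changes $g$ to at most
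$$(1-\eta)g+2\tilde z_\ell\cdot\epsilon\cdot2\eta.$$
Initially $g=0$, so $g\le4\epsilon\tilde z_\ell$ throughout. The expected cost is at most $(1+4\epsilon)c(\tilde z)$.

**Variance.** Fix a set $J$ of cross links. Let $N$ and $N'$ count their home pieces in $\xi$ and $\xi'$, respectively. Both have mean $m=\tilde z(J)\ge x(J)$, and $\mathrm{Var}\,N'\le|L|m$.

Given $\xi$, $\xi'$ and the segments, the next value of $N$ has mean $(1-\eta)N+\eta N'$. Its conditional variance is at most $\eta\sum_i n_i^2$, where $n_i$ counts the home pieces of $J$ in segment $i$. The states differ on at most $2m$ such pieces in expectation, so $\mathbf E\sum_i n_i^2\le8m/\epsilon$. Hence a step changes $v=\mathrm{Var}\,N$ to at most
$$(1-\eta)^2v+\eta^2|L|m+8\eta m/\epsilon\ \le\ (1-\eta)v+\eta(1+8/\epsilon)m.$$
Initially $v\le|L|m$. At the end, $v\le(2+8/\epsilon)m\le10m/\epsilon$.

**Completion.** Let $Y$ consist of the cross links whose home pieces are in the final state, together with an independent sample of the extra links with marginals $x$. Buy these extra links. The set $Y$ is $\nu$-concentrated on $L^*$ with $\nu=10/\epsilon$, and $t\ge\rho=3\nu/\epsilon^5$. By Lemma 4.4, every edge with positive demand outside the cells satisfies condition (b) of Lemma 3.2. That lemma completes the solution. □

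## 8. ANALYSIS OF THE OVERALL ALGORITHM

*Proof of Theorem 3.1.* For fixed $\epsilon$, the construction of $(LP_x)$ takes polynomial time. There are polynomially many configurations, and we can optimize over $Q$ by Theorem 2.2. The system depends on $x$ only through choices of sets and bounded integers, so its facet complexity is polynomial in the size of the instance.

By the equivalence of optimization and separation [13], we can either find a solution with $y=x$, or separate $x$ from the projection of $(LP_x)$ onto $y$. In the latter case, Lemma 5.3 shows that the inequality is valid for every feasible set.

In the former case, (5), (6) and the bound on the split links give
$$C_{\rm I}+C_{\rm II}\le(3+16\epsilon)c(x).$$
Apply Lemma 6.1 if $C_{\rm I}\le C_{\rm II}$, and Lemma 7.2 otherwise. The expected cost is at most $(\frac32+O(\epsilon))c(x)$. □

*Proof of Theorem 1.1.* By Lemma 2.1(b), the optimum of $(LP_0)$ is within a factor 2 of $\mathrm{opt}$. We can therefore list $O(1/\epsilon)$ budgets $\tau$, one of which lies in $[\mathrm{opt},(1+\epsilon)\mathrm{opt}]$.

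For each budget in increasing order, run the ellipsoid method on the constraints of $(LP_0)$ and $c(x)\le\tau$. At a point satisfying these constraints, call Theorem 3.1. Continue if it returns an inequality, and stop if it returns a feasible set.

All returned inequalities have polynomial encoding length. Thus, in polynomial time, a run either returns a feasible set or finds that the inequalities generated are inconsistent [13]. The latter is impossible for $\tau\ge\mathrm{opt}$, since an optimal solution satisfies them all. Hence we stop with $\tau\le(1+\epsilon)\mathrm{opt}$, and the expected cost is at most $(\frac32+O(\epsilon))\mathrm{opt}$. Rescaling $\epsilon$ proves the theorem. □
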